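# Negatively curved 3-manifolds that are not hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an open subset of $\mathbb R^3$ that admits complete metrics with sectional curvature arbitrarily close to $-1$, but whose fundamental group is not Kleinian. More generally, for every real $p\ge1$ there is an open subset of $\mathbb R^3$ that admits a complete metric with $-b^2\le K\le-1$ exactly when $b>p$. The examples are infinite books of $I$-bundles. We determine exactly which of these books are hyperbolic. The answer depends on the convergence of $\sum 1/g_i$, where the $g_i$ are the genera of the pages.

## 1. Introduction

For $b\ge 1$, call a connected manifold **$b$-pinched** if it admits a complete Riemannian metric with sectional curvature $-b^2\le K\le -1$. Thus 1-pinched means hyperbolizable.

### Previous results

An orientable $b$-pinched 3-manifold with finitely generated fundamental group is hyperbolizable. This follows from the geometrization theorem of Thurston and Perelman, together with the tameness theorem of Agol and Calegari–Gabai, which Bowditch [Bo2] extended to pinched curvature.

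In each dimension at least 4, Gromov and Thurston [GT] found closed negatively curved manifolds that need arbitrarily large pinching. They also found closed non-hyperbolic manifolds with pinching arbitrarily close to 1. Optimal pinching constants are hard to compute [Be, §5]. Belegradek and Kapovitch [BK] computed them for virtually nilpotent fundamental groups.

Agol asked for a characterization of the hyperbolic 3-manifolds with infinitely generated fundamental group [DHM]. In particular, he asked whether it suffices that all finitely generated covers be hyperbolizable and that $\pi_1$ have no infinitely divisible subgroup. Cremaschi gave a counterexample [C1], and then one that is not even homotopy equivalent to a hyperbolic manifold [C2].

The most general hyperbolization theorem we know is also Cremaschi's [C3]. It concerns manifolds exhausted by compact hyperbolizable submanifolds with incompressible boundary of *bounded genus*. Such a manifold is hyperbolizable if and only if its maximal bordification has no doubly peripheral annulus.

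### New results

We show that hyperbolization fails in infinite type even for manifolds that already carry almost hyperbolic metrics.

**Theorem A.** *For every real $p\ge1$ there is a connected open set $M_p\subset\mathbb R^3$ such that:*

1. *$M_p$ is $b$-pinched for every $b>p$;*
2. *no $p$-pinched 3-manifold has fundamental group isomorphic to $\pi_1M_p$.*

So both phenomena of Gromov and Thurston occur in dimension three, and every number $p\geq 1$ is an optimal pinching constant. The case $p=1$ has a version without cusps.

**Theorem B.** *There is a connected open set $M\subset\mathbb R^3$ that is not hyperbolizable but admits, for every $\varepsilon>0$, a complete metric with $|K+1|\le\varepsilon$, with $K\to-1$ at infinity, and with injectivity radius bounded away from zero.*

To our knowledge, no pinched negatively curved 3-manifold was previously known to be non-hyperbolizable.

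Here are the examples. Let $\Delta$ be the closed unit disc. Let $(J_i)_{i\in\mathbb N}$ be disjoint nonempty open arcs in $\partial\Delta$ with dense union. Let $F_i$ be the compact orientable surface of genus $g_i\ge1$ with one boundary circle. Identify each $\partial F_i$ with $S^1$, and glue along the annuli $S^1\times J_i$ to form
$$B=\Big(S^1\times\big(\operatorname{int}\Delta\cup\textstyle\bigcup_i J_i\big)\Big)\ \cup\ \bigcup_i\,(F_i\times J_i),\qquad B^*=B\setminus(S^1\times\{0\}).$$
These are open 3-manifolds. We call $B$ the **book**, $B^*$ the **cusped book**, and the sets $F_i\times J_i$ the **pages**. A point $y\in\partial\Delta$ is **singular** if, for every neighbourhood $W$ of $y$,
$$\sum_{i:\,J_i\cap W\ne\emptyset}\frac1{g_i}=\infty .$$

**Theorem C.**

1. *$B^*$ is hyperbolizable if and only if $\sum_i1/g_i<\infty$. If the series diverges, then $\pi_1B^*$ is not isomorphic to a discrete subgroup of $\mathrm{PSL}_2\mathbb C$.*
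2. *$B$ is hyperbolizable if and only if there is at most one singular point.*

**Theorem D.**

1. *If $q\ge1$ and $\sum_i g_i^{-q}<\infty$, then $B$ and $B^*$ are $b$-pinched for every $b>q$.*
2. *If $\pi_1B^*$ is the fundamental group of a $b$-pinched 3-manifold, then $\#\{i:g_i\le G\}=O(G^b)$ as $G\to\infty$.*

*Consequently*
$$\inf\{b\geq 1: B^*\text{ is }b\text{-pinched}\}=\inf\Big\{q\ge1:\sum_i g_i^{-q}<\infty\Big\}.$$

The example of [C1] is the book with all $g_i=1$ whose arcs accumulate, from both sides, at exactly two points. The annulus joining those two points is the obstruction in [C1, C3]. That annulus is present whatever the genera are, yet the book is hyperbolizable for $g_i=i^2$. Thus the criterion of [C3] does not extend to unbounded genus. We do not characterize all hyperbolizable open 3-manifolds, but Theorem C shows that any characterization must detect the convergence of a series.

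### Sources of the methods

The construction in §3 is a Klein–Maskit combination of Fuchsian pieces; compare the treatment of finite books in [CMT]. We carry it out in a cusp whose two directions expand at different rates. The obstruction in §4 is inspired by Thurston's use of growth rates of branched surfaces [T2] and by Pansu's length–area estimates for pinching [Pa]. The sharp obstruction in §5 rests on the $\log(2k-1)$ theorem [ACCS, ACS].

## 2. Topology of books

Let $\gamma$ be the class of the $S^1$ factor. Put $H_i=\pi_1F_i$ and $P=\pi_1(S^1\times(\operatorname{int}\Delta\setminus\{0\}))\cong\mathbb Z^2$. By van Kampen's theorem, $\pi_1B$ is the amalgam of all the $H_i$ over the common subgroup $\langle\gamma\rangle$. The group $\pi_1B^*$ is the amalgam of $P$ and all the $H_i$ over $\langle\gamma\rangle$.

We use two consequences of the normal form theorem for amalgams [Se, §I.1].

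**(N1)** Suppose an element is written as a product of elements of the factors, none in $\langle\gamma\rangle$, with consecutive terms in different factors. Then the element determines the sequence of factors.

**(N2)** Subgroups of distinct factors, each containing $\langle\gamma\rangle$, generate their amalgam over $\langle\gamma\rangle$.

Also, $\gamma$ is not a proper power in the free group $H_i$. Hence $\langle\gamma,h\rangle$ is free of rank two for every $h\in H_i\setminus\langle\gamma\rangle$.

Books are open subsets of $\mathbb R^3$. To see this, write $S^3=(S^1\times\Delta)\cup(D^2\times\partial\Delta)$. In $D^2\times J_i$, add $g_i$ handles to a disc $D^2\times\{y\}$. Take the union of a thin open product neighbourhood of this surface and a thin open collar of $S^1\times J_i$. This is a copy of $F_i\times J_i$ with the required boundary. So $B$ and $B^*$ are proper open subsets of $S^3$.

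## 3. Construction of the metrics

### 3.1 Inserting a page

For $g\ge1$, glue $4g-2$ ideal triangles with zero shears to obtain a complete hyperbolic surface $S$ of genus $g$ with one cusp. Its group is a subgroup of $\mathrm{PSL}_2\mathbb Z$ with cusp width $12g-6\ge6g$. So $S$ contains the embedded horocusp
$$\{(x,u)\in\mathbb R/\mathbb Z\times(1/(6g),\infty)\}\quad\text{with metric}\quad u^{-2}(dx^2+du^2).$$

Put $F=S\setminus\{u>1/g\}$. Every essential loop in $F$ has length at least $1/2$. Indeed, hyperbolic elements of $\mathrm{PSL}_2\mathbb Z$ translate by at least $2\operatorname{arccosh}(3/2)$. Parabolic elements of $\pi_1S$ move points lying over $F$ by at least $2\operatorname{arcsinh}(1/2)$.

Give $S\times\mathbb R$ the hyperbolic metric $ds^2+\cosh^2(s)\,ds_S^2$. Over the horocusp, the substitution $\bar y=u\tanh s$, $t=u/\cosh s$ turns this metric into
$$t^{-2}(dx^2+d\bar y^2+dt^2).\tag{1}$$
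It takes $\partial F\times\mathbb R$ to $\{\bar y^2+t^2=g^{-2}\}$. So, in a manifold containing a chart (1) with $x\in\mathbb R/\mathbb Z$, we may remove the **tunnel** $\{\bar y^2+t^2<g^{-2}\}$ and glue in $F\times\mathbb R$. The resulting metric is smooth, and it is hyperbolic on and near the new piece. We call this *inserting a page of genus $g$*.

### 3.2 The main construction

**Proposition 1.** *Let $q\ge1$ and $0<\eta<1/2$. Let $\theta:\mathbb R\to\mathbb R$ be smooth, with $\theta=0$ on $(-\infty,0]$, $0\le\theta'\le q-1$ and $|\theta''|\le\eta$. Suppose that*
$$\sum_i g_i^{-1}e^{-\theta(\log g_i)}<\infty.\tag{2}$$
*Then $B^*$ and $B$ carry complete metrics with $-q^2-2\eta\le K\le-1+2\eta$. Moreover:*

- *if $\theta\equiv0$, the metric on $B^*$ is hyperbolic;*
- *the injectivity radius of $B$ is bounded away from zero;*
- *if $\theta'$ and $\theta''$ tend to $0$ at $+\infty$, then $K\to-1$ at infinity in $B$.*

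*Proof.* **Step 1: a warped cusp.** Choose $D\ge1$ with $(q-1)/D\le\eta$. Choose a smooth function $\sigma$ with $0\le\sigma''\le1/D$, with $\sigma(s)=0$ for $s\le-D$, and with $\sigma(s)=s$ for $s\ge D$. Put
$$w_i=\log g_i-D-1,\qquad \lambda_i=2g_i^{-1}e^{-\theta(w_i)}.$$
By (2), $g_i\to\infty$. Since $\theta$ is Lipschitz, also $\sum\lambda_i<\infty$.

Take a finite nonatomic measure of full support on $\partial\Delta$ that gives each $J_i$ mass greater than $4\lambda_i$. It identifies $\partial\Delta$ with a metric circle $\Lambda$, whose length $|\Lambda|$ can be taken as large as we like. Choose $y_i$ with $[y_i-2\lambda_i,y_i+2\lambda_i]\subset J_i$.

Choose $w:\Lambda\to(-\infty,+\infty]$ as follows.

- On $|y-y_i|\le\lambda_i$, it equals $w_i$.
- On $|y-y_i|<2\lambda_i$, it is smooth, at least $w_i$, and tends to $+\infty$ at both ends.
- Elsewhere it equals $+\infty$.

Since $w_i\to\infty$, the function $w$ is continuous. Set
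$$\psi(r,y)=r-\sigma(r-w(y)),$$
with $\sigma(-\infty)=0$. Near any point at which $w=\infty$ we have $\psi=r$, so $\psi$ is smooth everywhere.

On $\mathbb R/\mathbb Z\times\Lambda\times\mathbb R$, with coordinates $(x,y,r)$, consider
$$dr^2+f_1(r)^2dx^2+f_2(r,y)^2dy^2,\qquad f_1=e^r,\quad f_2=e^{r+\theta(\psi(r,y))}.\tag{3}$$
For any metric of this form, the connection forms of the coframe $(dr,f_1dx,f_2dy)$ are, up to sign, $\partial_rf_1\,dx$, $\partial_rf_2\,dy$ and $0$. Hence the curvature operator is diagonal on the coordinate planes, whose sectional curvatures are
$$-\frac{\partial_r^2f_1}{f_1},\qquad-\frac{\partial_r^2f_2}{f_2},\qquad-\frac{\partial_rf_1\,\partial_rf_2}{f_1f_2}.\tag{4}$$
No $y$-derivatives occur, so the rapid variation of $w$ does no harm.

Put $v=\partial_rf_2/f_2$. Then
$$v=1+\theta'(\psi)(1-\sigma')\in[1,q],\qquad \partial_rv=\theta''(\psi)(1-\sigma')^2-\theta'(\psi)\sigma''.\tag{5}$$
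The numbers (4) are $-1$, $-v^2-\partial_rv$ and $-v$. Since $|\partial_rv|\le2\eta$, all sectional curvatures lie in the required interval.

**Step 2: the pages.** On the box $|y-y_i|\le\lambda_i$, $r\ge\log g_i-1$ we have $\psi=w_i$. In the coordinates
$$\bar y=e^{\theta(w_i)}(y-y_i),\qquad t=e^{-r},$$
the metric (3) becomes (1), and the box becomes $|\bar y|\le2/g_i$, $0<t\le e/g_i$. Insert a page of genus $g_i$ in this box. The tunnels are disjoint and locally finite, so doing this for all $i$ gives a smooth Riemannian manifold $M$.

Extend $r$ over the $i$-th page by $r=\log(g_i\cosh s)$. The extension is continuous and 1-Lipschitz. It is proper because $g_i\to\infty$. Thus $M$ is complete. If $\theta\equiv 0$, it is hyperbolic.

We check that $M\cong B^*$. The union of the tunnels is $\{0<t<\tau(y)\}$ for a continuous function $\tau\ge0$ on $\Lambda$. Put
$$\tau_1(y)=2\tau(y)+\min\Big\{1,\operatorname{dist}\big(y,\Lambda\setminus\textstyle\bigcup J_i\big)\Big\}.$$
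This function is positive exactly on $\bigcup J_i$. Using $t-\tau_1(y)$ as a radial coordinate, we get
$$\{t>0,\ t\ge\tau_1(y)\}\ \cong\ S^1\times\Big((\operatorname{int}\Delta\setminus\{0\})\cup\textstyle\bigcup J_i\Big).$$
Over $J_i$, the remaining region $\{t>0,\ \tau\le t\le\tau_1\}$ is homeomorphic to $S^1\times[0,1]\times\mathbb R$. It is a collar attached to the page $F_i\times\mathbb R$. Hence $M\cong B^*$.

**Step 3: filling the cusp.** We use the interpolation from the Gromov–Thurston $2\pi$ theorem. On $\{r\le-1\}$ there are no tunnels, and $f_1=f_2=e^r$. Define $r_0$ by $|\Lambda|e^{r_0}=\pi$, with $|\Lambda|$ so large that $r_0<-2$. Fix a smooth function $\beta:\mathbb R\to[0,1]$ equal to $1$ for $r\le-2$ and to $0$ for $r\ge-1$.

Discard $\{r<r_0\}$, and on $r_0\le r\le-1$ use
$$f_1=e^r+\beta(r)e^{2r_0-r},\qquad f_2=e^r-\beta(r)e^{2r_0-r}.$$
For $r\le-2$ these are $2e^{r_0}\cosh(r-r_0)$ and $2e^{r_0}\sinh(r-r_0)$. They describe a hyperbolic tube about a closed geodesic, with total angle $2e^{r_0}|\Lambda|=2\pi$. On $[-2,-1]$ the numbers (4) tend uniformly to $-1$ as $|\Lambda|\to\infty$.

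For large $|\Lambda|$ we therefore get a complete smooth metric with the required curvature bounds. The $y$-circle has been filled, so the manifold is $B$.

**Step 4: the remaining properties.** Let $U\subset B$ be the complement of the inserted pages, together with their collars $\{1/(6g_i)<u\le1/g_i\}\times\mathbb R$. Then $U$ is an open solid torus. The map $x:U\to\mathbb R/\mathbb Z$ induces an isomorphism on $\pi_1$, and $|dx|\le e^{-r_0}$. So essential loops in $U$ have length at least $e^{r_0}$.

The projection $F_i\times\mathbb R\to F_i$ is 1-Lipschitz, so essential loops in a page have length at least $1/2$. The collars have width at least $\log6>1$, so every loop of length less than 1 lies in $U$ or in a page. This bounds the injectivity radius from below.

Finally, suppose $\theta',\theta''\to0$. Outside the compact set $\{r\le-1\}$, the curvature differs from $-1$ only at points off the pages where $r\le w(y)+D$. At those points $\psi\ge r-D$. So (5) shows that $K\to-1$ uniformly as $r\to\infty$. Since $r:B\to[r_0,\infty)$ is proper, this finishes the proof. ∎

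**Proposition 2.** *If there is at most one singular point, then $B$ is hyperbolizable.*

*Proof.* A singular point lies in no $J_i$. So we can choose $y_\infty\notin\bigcup J_i$ such that no other point is singular. There is then a locally finite nonatomic measure of full support on $\partial\Delta\setminus\{y_\infty\}$ that is infinite near both ends and gives each $J_i$ mass greater than $2/g_i$. Use it to identify $\partial\Delta\setminus\{y_\infty\}$ with $\mathbb R$. Choose $y_i$ with $[y_i-1/g_i,y_i+1/g_i]\subset J_i$.

Give $\mathbb R/\mathbb Z\times\mathbb R\times(0,\infty)$ the metric $t^{-2}(dx^2+dy^2+dt^2)$. For each $i$, insert a page of genus $g_i$ in the tunnel centred at $y_i$. The tunnels are disjoint and locally finite, so the result is a smooth hyperbolic manifold. Since $\mathbb R\times[0,\infty)\cong\Delta\setminus\{y_\infty\}$, the argument of Step 2 identifies it with $B$.

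Extend $r=-\log t$ and $y$ over the $i$-th page by $r=\log(g_i\cosh s)$ and $y=y_i+g_i^{-1}\tanh s$. Then $|dr|\le1$, $|dy|\le e^{-r}$, and $(r,y)$ is a proper map to $\mathbb R^2$. A path of finite length therefore stays in a compact set, so the metric is complete. ∎

## 4. The obstruction in variable curvature

This section proves Theorem D(2). Let $N=X/\Gamma$ be a complete 3-manifold with $-b^2\le K\le-1$, where $X$ is simply connected and $\Gamma=\pi_1B^*$.

The idea is as follows. Go a distance $R\approx\log G$ out from the cusp. A page of area $O(G)$ must overlap itself there. The circles transverse to the pages have length $O(e^{bR})$. If there are many more than $G^b$ pages, then many of them pass close to each other. Alternating between self-overlaps and changes of page produces more orbit points than $X$ can hold.

### 4.1 Cusp coordinates

We use three standard facts.

- The subgroup $P\cong\mathbb Z^2$ fixes a point $\xi\in\partial X$ and preserves the horospheres centred there. The stabilizer of $\xi$ in $\Gamma$ is virtually nilpotent [Bo1].
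- Let $r$ be a Busemann function at $\xi$, tending to $-\infty$ towards $\xi$. It is $C^2$. For $s\ge0$, its time-$s$ gradient flow multiplies the lengths of vectors tangent to horospheres by factors in $[e^s,e^{bs}]$ [HI].
- The geodesic cone from a point of $X$ over a geodesic segment has area at most $\pi$ [IY].

Put $Y=X/P$. The surface $T=\{r=0\}\subset Y$ has fundamental group $\mathbb Z^2$, so it is a torus. Choose a $C^1$ diffeomorphism $(x,y):T\to(\mathbb R/\mathbb Z)^2$ such that $x$ has degree one on $\gamma$. Extend $x$ and $y$ to be constant on flow lines. Then $(x,y,r)$ are $C^1$ coordinates on $Y$. There is $C_1\ge1$ such that, for $r\ge0$,
$$|dx\wedge dr|\le C_1e^{-r},\qquad|\partial_y|\le C_1e^{br}.\tag{6}$$

### 4.2 Surfaces of controlled area

Fix $o\in X$. Triangulate $F_i$ with $4g_i-1$ triangles and a single vertex, which lies on the boundary. Realize the inclusion $H_i\to\Gamma$ by a map $F_i\to N$. Send the vertex to the image of $o$, the edges to geodesic loops, and the triangles to geodesic cones.

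The boundary loop is the projection of $[o,\gamma o]$. Flowing this segment towards $\xi$ sweeps out a half-cylinder in $N$, whose area is finite and independent of $i$. We obtain piecewise $C^1$ maps
$$\varphi_i:S_i=F_i\cup(\partial F_i\times[0,\infty))\to N,\qquad\operatorname{Area}(\varphi_i)\le C_2g_i,\tag{7}$$
where $C_2\ge1$ is independent of $i$. Area is counted with multiplicity, and we regard it as a measure on the domain. Each $\varphi_i$ is proper, because the injectivity radius of $N$ tends to zero along the half-cylinder.

Let $\tilde\varphi_i:\tilde S_i\to X$ be the $H_i$-equivariant lift. It descends to a map $\hat\varphi_i:\hat S_i\to Y$, where $\hat S_i=\tilde S_i/\langle\gamma\rangle$ is an open annulus.

**Lemma 3.** *The map $\Phi_i=(x,r)\circ\hat\varphi_i:\hat S_i\to\mathbb R/\mathbb Z\times\mathbb R$ is proper and surjective.*

*Proof.* Since $H_i\cap P=\langle\gamma\rangle$, the annulus $\hat S_i$ is a component of the fibre product $S_i\times_NY$. So $\hat\varphi_i$ is proper, and hence so is $\Phi_i$. It follows that $r\circ\hat\varphi_i$ tends to $+\infty$ or to $-\infty$ at each end of $\hat S_i$.

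One end is a lift of the half-cylinder, and there the limit is $-\infty$. Now take $h\in H_i\setminus\langle\gamma\rangle$. The group $\langle\gamma,h\rangle$ is not virtually nilpotent, so $h\xi\ne\xi$. The image of $\tilde\varphi_i$ contains a geodesic ray to $h\xi$, along which $r\to+\infty$. So the limit at the other end is $+\infty$.

Thus $\Phi_i$ sends the two ends to different ends. It also induces an isomorphism on $\pi_1$, so it has degree $\pm1$. ∎

### 4.3 Two equivalence relations

Fix $G\ge1$ and a finite set $I$ of $n$ indices with $g_i\le G$. Define $R$, $m$ and $k$ by
$$e^R=2C_1C_2G,\qquad m=\lceil C_1e^{b(R+1)}\rceil,\qquad k=\lfloor e^{2b}\rfloor+1.$$
We will show that $n\le2km$. Since $m=O(G^b)$, this proves Theorem D(2). Suppose, for a contradiction, that $n>2km$.

Let $Z=\mathbb R/\mathbb Z\times[R,R+1]$, with Lebesgue measure. By Lemma 3, the set $\Phi_i^{-1}(Z)$ is compact and maps onto $Z$. A continuous surjection of compact metric spaces has a Borel section. Choose one and call it $s_i:Z\to\hat S_i$.

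Give $V=I\times Z$ the product $\mu$ of counting measure and Lebesgue measure, so that $\mu(V)=n$. Divide the $y$-circle into $m$ equal half-open intervals. Define two equivalence relations on $V$:

- $(i,z)\sim_1(j,z')$ if $i=j$ and the points $s_i(z)$, $s_i(z')$ have the same image in $S_i$.
- $(i,z)\sim_2(j,z')$ if $z=z'$ and the $y$-coordinates of $\hat\varphi_i(s_i(z))$ and $\hat\varphi_j(s_j(z))$ lie in the same interval.

Both relations are Borel and have finite classes. For $\sim_1$, finiteness follows from the compactness of $\Phi_i^{-1}(Z)$. By (6), the points of $Y$ corresponding to $\sim_2$-equivalent elements are at distance at most 1.

**Lemma 4.** *There is a nonempty set $V_\infty\subset V$ in which every element is $\sim_1$-equivalent to at least one other element of $V_\infty$, and $\sim_2$-equivalent to at least $k$ other elements of $V_\infty$.*

*Proof.* First let $E=\bigcup_i\{i\}\times E_i$ be a Borel set meeting each $\sim_1$-class at most once. Then $s_i(E_i)$ injects into $S_i$. By the area formula, (6) and (7),
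$$|E_i|\le\int_{s_i(E_i)}|\hat\varphi_i^*(dx\wedge dr)|\le C_1e^{-R}\operatorname{Area}(\varphi_i)\le\tfrac12 .$$
So $\mu(E)\le n/2$.

Next let $E'$ be a Borel set meeting each $\sim_2$-class at most $k$ times. There are at most $m$ classes over each $z\in Z$, so $\mu(E')\le km$.

Starting from $V$, perform the following two operations alternately, infinitely often.

1. Delete every point that is the only remaining member of its $\sim_1$-class.
2. Delete every point whose $\sim_2$-class has at most $k$ remaining members.

All the sets involved are Borel, by the Lusin–Novikov theorem on Borel relations with countable sections. When an operation deletes a point from a class of its relation, it empties that class. So the set of all points ever deleted by the first operation meets each $\sim_1$-class at most once. The set of all points ever deleted by the second meets each $\sim_2$-class at most $k$ times.

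The total deleted measure is therefore at most $n/2+km<n$. Let $V_\infty$ be the nonempty set that remains. Each class is finite, so it stabilizes after finitely many steps. Hence $V_\infty$ has the stated properties. ∎

### 4.4 Too many orbit points

For $v=(i,z)\in V$, choose a lift $\tilde v\in\tilde S_i$ of $s_i(z)$, and put $o_v=\tilde\varphi_i(\tilde v)\in X$. We can choose the lifts in compact sets. Since $I$ is finite, there is then a constant $C_3$ with $d(o,o_v)\le C_3$ for all $v$. The two relations have the following meaning.

- If $v\sim_1v'$ and $v\ne v'$, with common index $i$, then $\tilde v=h\tilde v'$ for some $h\in H_i$. Hence $o_v=h\,o_{v'}$. Moreover $h\notin\langle\gamma\rangle$, because $s_i$ is injective.
- If $v'\sim_2v''$ and $v'\ne v''$, then their indices differ, and $d(o_{v'},u\,o_{v''})\le1$ for some $u\in P$.

For each $v\in V_\infty$, fix a partner $v'\in V_\infty\setminus\{v\}$ with $v\sim_1v'$. Fix $v_0\in V_\infty$. By Lemma 4, for each $l\geq 1$ there are at least $k^l$ chains in $V_\infty$ of the form
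$$v_0\sim_1v_0'\sim_2v_1\sim_1v_1'\sim_2\cdots\sim_2v_l\sim_1v_l',\qquad v_{j+1}\ne v_j'.$$
Let $i_j$ be the index of $v_j$. Consecutive indices differ. Different chains have different sequences $(i_0,\dots,i_l)$, because the members of a $\sim_2$-class have distinct indices.

Each chain gives an element
$$\alpha=h_0u_1h_1\cdots u_lh_l,\qquad h_j\in H_{i_j}\setminus\langle\gamma\rangle,\quad u_j\in P.$$
The triangle inequality gives $d(o_{v_0},\alpha\,o_{v_l'})\le l$, so $d(o,\alpha o)\le l+2C_3$. Absorb each $u_j$ that lies in $\langle\gamma\rangle$ into $h_j$. Then (N1) shows that $\alpha$ determines $(i_0,\dots,i_l)$. Thus the ball of radius $l+2C_3$ about $o$ contains at least $k^l$ points of the orbit $\Gamma o$.

Small balls of a fixed radius about these orbit points are disjoint. Since $K\ge-b^2$ and $\dim X=3$, Bishop's volume comparison gives $k^l=O(e^{2bl})$ as $l\to\infty$. This contradicts $k>e^{2b}$, and proves Theorem D(2). ∎

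## 5. The sharp obstruction in constant curvature

For $b=1$, the preceding section gives $\#\{i:g_i\le G\}=O(G)$. To obtain the convergence of $\sum1/g_i$, we use a theorem of Anderson, Canary, Culler and Shalen [ACCS], in the general form proved in [ACS, Theorem 4.1].

**The $\log(2k-1)$ theorem.** *If $\alpha_1,\dots,\alpha_k$, with $k\ge2$, freely generate a discrete subgroup of $\mathrm{PSL}_2\mathbb C$, then for every $o\in\mathbb H^3$,*
$$\sum_{j=1}^k\frac1{1+e^{d(o,\alpha_jo)}}\le\frac12 .$$

In particular, any finite or countable free basis $(\alpha_j)$ of a discrete group satisfies
$$\sum_je^{-d(o,\alpha_jo)}\le1.\tag{8}$$

Throughout this section, $\Gamma$ is $\pi_1B$ or $\pi_1B^*$, realized as a discrete subgroup of $\mathrm{PSL}_2\mathbb C$. If $\gamma$ is loxodromic, let $A$ be its axis and $\ell$ its translation length. If $\gamma$ is parabolic, let $A$ be the horoball $\{z:d(z,\gamma z)\le1\}$ and put $\ell=1$.

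**Lemma 5.** *There is $c=c(\ell)>0$ with the following property. Each $H_i$ contains a finite set $\mathcal H_i$, not containing $\gamma$, such that $\{\gamma\}\cup\mathcal H_i$ is a free basis of a subgroup and*
$$\sum_{h\in\mathcal H_i}e^{-d(A,hA)}\ge\frac c{g_i}.$$

*Proof.* Write $g=g_i$ and $H=H_i$.

*A pleated surface.* We use Thurston's standard construction; see [T1]. Take an ideal triangulation of the interior of $F_i$. The ideal vertices of its universal cover are the cosets $h\langle\gamma\rangle$. Send $h\langle\gamma\rangle$ to $h\xi$, where $\xi$ is a fixed point of $\gamma$. These points are distinct, since a discrete free group of rank two fixes no point at infinity. Straighten the triangles, pull back the metric, and complete it.

This gives a finite-area hyperbolic surface $S$ of genus $g$ and an $H$-equivariant 1-Lipschitz map $\tilde S\to\mathbb H^3$. In the loxodromic case, $S$ has one geodesic boundary component $Q$, of length $\ell$. In the parabolic case, $S$ has one cusp, and we let $Q$ be the embedded closed horocusp with boundary length 1.

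In both cases the $\gamma$-invariant lift $\tilde Q$ of $Q$ maps into $A$. The closure $F$ of $S\setminus Q$ is a compact surface whose boundary has length $\ell$.

*The spine.* Let $\mathcal G$ be the set of points of $F$ having at least two shortest paths to $Q$. This is the usual spine [BE, U]. It is a finite geodesic graph whose vertices have valence at least 3, and $F$ deformation retracts onto it along the normals to $\partial F$. Since $\chi(\mathcal G)=1-2g$, it has at most $6g-3$ edges.

For each edge $a$, take the two shortest paths to $Q$ from an interior point of $a$. Their union is the *dual arc* of $a$. The dual arcs are disjoint. Closing a dual arc along $\partial F$, through a basepoint on $\partial F$, gives an element $h_a\in H$. The edge $a$ lifts into the bisector of $\tilde Q$ and $h_a\tilde Q$. Put $d_a=d(\tilde Q,h_a\tilde Q)$, so that $d(A,h_aA)\le d_a$.

The orthogonal projection of that whole bisector to the boundary line or horocycle of $\tilde Q$ has length
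$$2\operatorname{arcsinh}\big(1/\sinh(d_a/2)\big)\qquad\text{or}\qquad2e^{-d_a/2},$$
respectively. So each side of $a$ projects to a subset of $\partial F$ of length at most $C_\ell e^{-d_a/2}$. For small $d_a$ we use here that $\partial F$ has length $\ell$.

These projections cover $\partial F$, so $\ell\le2C_\ell\sum_ae^{-d_a/2}$. By Cauchy–Schwarz,
$$\sum_ae^{-d_a}\ge\frac{\ell^2}{24\,C_\ell^2\,g}.\tag{9}$$

*An independent subset.* Select three half-edges at each vertex of $\mathcal G$. View each selected half-edge as a link from its vertex to its edge. This defines a bipartite multigraph in which the vertices of $\mathcal G$ have degree 3 and the edges of $\mathcal G$ have degree at most 2. By König's edge-colouring theorem, we can colour the selected half-edges with three colours so that every vertex of $\mathcal G$ sees each colour once.

Let $\mathcal E_j$ be the set of edges having no half-edge of colour $j$. The three sets $\mathcal E_j$ cover all edges. So one of them, say $\mathcal E=\mathcal E_1$, carries at least a third of the sum in (9).

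Colour 1 assigns to each vertex an incident edge outside $\mathcal E$, and distinct vertices receive distinct edges. So, after the open edges in $\mathcal E$ are removed, each component of $\mathcal G$ has at least as many edges as vertices. None of these components is a tree. Equivalently, cutting $F$ along the dual arcs of $\mathcal E$ leaves no disc.

It follows that a regular neighbourhood of the union of $\partial F$ and these arcs is $\pi_1$-injective in $F$. Its fundamental group is free on $\gamma$ and the $h_a$ with $a\in\mathcal E$. Take $\mathcal H_i=\{h_a:a\in\mathcal E\}$. ∎

**Lemma 6.** *Let $L\le\Gamma$ be generated by $\gamma$ and some, possibly none, of the factors of the amalgam. Let $I$ be a set of indices $i$ for which $H_i$ is not one of those factors. Suppose there are a point $o\in\mathbb H^3$ and a constant $C$ such that*
$$d(Lo,hLo)\le d(A,hA)+C\qquad\text{for all }i\in I,\ h\in H_i\setminus\langle\gamma\rangle.\tag{10}$$
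*Then $\sum_{i\in I}1/g_i<\infty$.*

*Proof.* Let $\mathcal H=\bigcup_{i\in I}\mathcal H_i$. By (N2) and Lemma 5, the group generated by $L$ and $\mathcal H$ is the free product of $L$ with the free group on $\mathcal H$.

For each $h\in\mathcal H$, use (10) to choose $h'\in LhL$ with
$$d(o,h'o)\le d(A,hA)+C+1.$$
The assignment $h\mapsto h'$, together with the identity on $L$, is an automorphism of that free product. So the elements $h'$ freely generate a discrete group. By Lemma 5 and (8),
$$\sum_{i\in I}\frac c{g_i}\le\sum_{h\in\mathcal H}e^{-d(A,hA)}\le e^{C+1}.\qquad∎$$

**Proof of Theorem C(1).** If $\sum1/g_i<\infty$, apply Proposition 1 with $\theta\equiv0$.

Conversely, suppose $\Gamma=\pi_1B^*$ is discrete in $\mathrm{PSL}_2\mathbb C$. Then $P$ is parabolic and acts cocompactly on $\partial A$. For $h\in H_i\setminus\langle\gamma\rangle$, the horoballs $A$ and $hA$ have different centres, so $d(\partial A,h\partial A)=d(A,hA)$. Hence (10) holds with $L=P$ and $I=\mathbb N$, and Lemma 6 applies. ∎

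**Proof of Theorem C(2).** One direction is Proposition 2. For the other, suppose that there are two singular points and that $B=\mathbb H^3/\Gamma$. As $B$ is orientable, $\Gamma<\mathrm{PSL}_2\mathbb C$.

If $\gamma$ is loxodromic, then $L=\langle\gamma\rangle$ acts cocompactly on $A$. So (10) holds with $I=\mathbb N$, and $\sum1/g_i<\infty$. This is impossible when a singular point exists. Hence $\gamma$ is parabolic.

The arcs have dense union and contain no singular point. So each of the two intervals of $\partial\Delta$ between the two singular points contains one of the arcs. Call these arcs $J_a$ and $J_{a'}$, and join points $y_a\in J_a$ and $y_{a'}\in J_{a'}$ by a chord. Then
$$\Sigma=(F_a\times\{y_a\})\cup(S^1\times[y_a,y_{a'}])\cup(F_{a'}\times\{y_{a'}\})$$
is a closed, separating, $\pi_1$-injective surface in $B$. Its group is $L=\langle H_a,H_{a'}\rangle$.

The other indices fall into two sets $I_1$ and $I_2$, one for each side of $\Sigma$. The sum of $1/g_i$ diverges over each of them. The surface gives a splitting
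$$\Gamma=\Gamma_1*_L\Gamma_2,\qquad\Gamma_j=\langle L,\ H_i:i\in I_j\rangle.$$
Its Bass–Serre tree is dual to the preimage of $\Sigma$ in $\mathbb H^3$. The $L$-invariant lift $\tilde\Sigma$ corresponds to an edge $\mathbf e$, with endpoints $v_1$ and $v_2$ fixed by $\Gamma_1$ and $\Gamma_2$.

The injectivity radius of $B$ is bounded below on the compact set $\Sigma$. So a sufficiently small horoball $A_0\subset A$ misses the preimage of $\Sigma$, and determines a vertex $v$ of the tree. After exchanging the labels if necessary, $v$ lies on the same side of $\mathbf e$ as $v_2$.

Let $i\in I_1$ and $h\in H_i\setminus\langle\gamma\rangle$. Then $h\in\Gamma_1\setminus L$, so $\mathbf e$ and $h\mathbf e$ are distinct edges at $v_1$. The path from $v$ to $hv$ crosses both. Therefore every path from $A_0$ to $hA_0$ meets both $\tilde\Sigma$ and $h\tilde\Sigma$. This gives
$$d(\tilde\Sigma,h\tilde\Sigma)\le d(A_0,hA_0)\le d(A,hA)+2\,d(\partial A,\partial A_0).$$
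Since $L$ acts cocompactly on $\tilde\Sigma$, condition (10) holds with $I=I_1$. Lemma 6 now gives $\sum_{i\in I_1}1/g_i<\infty$, a contradiction. ∎

## 6. Proofs of Theorems D, A and B

**Proof of Theorem D.** Part (2) was proved in §4. For part (1), take any $\eta\in(0,1/2)$, and choose $\theta$ as in Proposition 1 with $\theta'=q-1$ near $+\infty$. Then $\theta(r)\ge(q-1)r-C$ for some $C$, so (2) follows from $\sum g_i^{-q}<\infty$. After rescaling, the metrics of Proposition 1 satisfy
$$-\frac{q^2+2\eta}{1-2\eta}\le K\le-1.$$
Taking $\eta$ small proves (1).

Finally, $\#\{i:g_i\le G\}=O(G^b)$ implies $\sum g_i^{-q}<\infty$ for every $q>b$. Together with (1) and (2), this gives the formula for the infimum. ∎

**Proof of Theorem A.** Let $M_p$ be a cusped book having $j\lceil2^{pj}\rceil$ pages of genus $2^j$ for each $j\ge1$. By §2, it is an open subset of $\mathbb R^3$.

We have $\sum g_i^{-q}<\infty$ for every $q>p$. So $M_p$ is $b$-pinched for every $b>p$, by Theorem D(1).

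For $G=2^j$, there are at least $jG^p$ pages of genus at most $G$. By Theorem D(2), no $p$-pinched 3-manifold has fundamental group $\pi_1M_p$. ∎

**Proof of Theorem B.** Let $M$ be a book with $g_i=i$, in which the even-indexed arcs converge to one point of $\partial\Delta$ and the odd-indexed arcs converge to another. Both points are singular. So $M$ is not hyperbolizable, by Theorem C(2).

Fix a smooth nondecreasing function $\theta_0$ that vanishes on $(-\infty,0]$ and equals $\sqrt r$ for $r\ge1$. For $\delta>0$, put $\theta=\delta\theta_0$. Condition (2) holds, because
$$\sum_{i\ge 3}\frac{e^{-\delta\sqrt{\log i}}}{i}<\infty .$$
The functions $\theta'$ and $\theta''$ tend to zero at $+\infty$, and they are uniformly $O(\delta)$. So Proposition 1 applies with $q=1+O(\delta)$ and $\eta=O(\delta)$. For small $\delta$ it gives a complete metric on $M$ with all three required properties. ∎
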